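# Bulk universality for correlated random matrices with degenerate covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known universality theorems for random matrices with general correlations require a uniformly positive definite covariance of the entries. We remove this assumption in the bulk, for real symmetric matrices. We replace it by an irreducibility condition: $H-E$ has no approximate $k\times(N-k)$ zero block in any pair of deterministic orthonormal bases. Under this condition we prove a local law, quantum unique ergodicity (QUE), and fixed-energy GOE universality with a polynomial rate, wherever the density is positive. No boundedness or stability assumption on the Dyson equation is needed.

## 1. Introduction

Let $H=A+W$ be a real symmetric $N\times N$ matrix, where $A$ is deterministic, $\|A\|\le C$ and $\mathbb EW=0$. Put $\langle X\rangle=N^{-1}\operatorname{Tr}X$, $\|X\|_2=\langle X^*X\rangle^{1/2}$, $G(z)=(H-z)^{-1}$ and $\mathcal S[X]=\mathbb E\,WXW$. For $\eta=\operatorname{Im}z>0$, the matrix Dyson equation
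$$-M^{-1}=z-A+\mathcal S[M],\qquad \operatorname{Im}M>0, \tag{1.1}$$
has a unique solution [HRS]. It is holomorphic, satisfies $\|M\|\le1/\eta$, and is the Stieltjes transform of a positive matrix-valued measure of mass $I$ supported in $[-C,C]$ [AEK]. By uniqueness, $M^T=M$. Set $\rho(z)=\pi^{-1}\langle\operatorname{Im}M(z)\rangle$ and $\rho(E)=\limsup_{\eta\downarrow0}\rho(E+i\eta)$.

### 1.1 Previous results

Two lower bounds on the covariance are in use. The first implies the second.

* **Fullness:** $N\,\mathbb E(\operatorname{Tr}WX)^2\ge c\operatorname{Tr}X^2$ for all real symmetric $X$.
* **Flatness:** $\mathcal S[X]\ge c\langle X\rangle$ for all $X\ge0$.

Che [C] proved energy-averaged bulk universality for finite-range dependent, possibly sparse matrices with a piecewise Lipschitz covariance profile. He assumed fullness, under the name positive definiteness. Ajanki, Erdős and Krüger [AEK] treated general rapidly decaying correlations. Erdős, Krüger and Schröder [EKS] allowed slow decay and arbitrary $A$. Erdős, Henheik and Riabov covered all spectral regimes [EHR1] and recently proved optimal QUE [EHR2]. By [LSY], the bulk results hold at fixed energy.

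All these universality theorems assume fullness, and the accompanying local laws and QUE bounds inside the spectrum assume at least flatness. Fullness lets one split off a GOE component without changing the covariance. It is described in [EHR1] as necessary for the three-step strategy.

Without fullness, universality is known for special structures. These include band matrices with independent entries (e.g. [XYYY, YY]) and, very recently, polynomials of Wigner matrices, treated by Guionnet, Huang and Wang [GHW] through the loop equations of [BH]. In [GHW] the Dyson equation lives in a matrix algebra of fixed dimension, where qualitative irreducibility suffices. That paper also announces a companion article on block Wigner matrices, which may overlap with the fixed-block case of our theorem.

### 1.2 The ensembles

Greek letters denote labels $\alpha=(a,b)$, and $\kappa(\alpha_0,\dots,\alpha_k)$ is the joint cumulant of $w_{\alpha_0},\dots,w_{\alpha_k}$. Sets $\mathcal N(\alpha)\ni\alpha$, closed under transposition, are *dependency neighbourhoods* if every family $(w_\alpha)_{\alpha\in\mathcal J}$ is independent of the family of entries outside $\bigcup_{\alpha\in\mathcal J}\mathcal N(\alpha)$. We consider two classes.

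**Dense class.** Here $q=N$ and $\tau=1$.

1. $\mathbb E|\sqrt Nw_\alpha|^p\le C_p$ for all $p$.
2. There are dependency neighbourhoods of size at most $CN^{1/2-\mu}$, for some $\mu>0$.
3. For each $k\ge1$, the $N^2\times N^2$ matrix with entries $\sum_{\alpha_2,\dots,\alpha_k}|\kappa(\alpha_0,\dots,\alpha_k)|$ has norm at most $C_kN^{-(k+1)/2}$.
4. There are real $N\times N$ matrices $K^{bd}$ with
$$N\,\mathbb E\,w_{ab}w_{cd}=K^{bd}_{ca}+K^{bc}_{da}, \tag{1.2}$$
such that the matrix $(\|K^{bd}x\|)_{b,d}$ has norm at most $C\|x\|$ for every vector $x$.

These follow from Assumptions 2.1–2.3 of [EHR1], with independence understood as above. In the notation of that paper, take $K^{bd}_{ca}=\frac12(\kappa_{\rm d}(ab,cd)+\kappa_{\rm c}(ab,dc))$.

**Sparse class.** Here $q=N^\tau$, with $\tau\in(0,1]$ and a range $r$ both fixed, and we put $\mu=\tau/2$.

1. $\mathbb E|w_\alpha|^p\le C_pN^{-1}q^{1-p/2}$ for $p\ge2$.
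2. The labels $(c,d)$ with $|a-c|\vee|b-d|\le r$, together with their transposes, form dependency neighbourhoods $\mathcal N(a,b)$.
3. $A_{ab}=0$ for $|a-b|>r$.

This is Che's model with a banded mean allowed and with no profile assumption.

For vectors, $\|x\|_\diamond$ denotes the $\ell^2$ norm in the dense class and the $\ell^1$ norm in the sparse class. For matrices, $\|B\|_\diamond$ is the larger of the induced norms of $B$ and $B^T$.

We write $X\prec Y$ if $\mathbb P(|X|>N^\varepsilon Y)\le N^{-D}$ for all $\varepsilon,D>0$ and large $N$. For a matrix $X$, put $X_{xy}=x^TXy$. Then $X\prec\Lambda$ means that $X_{xy}\prec\Lambda\|x\|_\diamond\|y\|_\diamond$ uniformly in deterministic $x,y$.

### 1.3 New results

We call $H$ **irreducible at $E$** if
$$\mathbb E\|P(H-E)Q\|_2^2\ge c_0\langle P\rangle\langle Q\rangle \tag{Irr}$$
for all deterministic orthogonal projections $P,Q$ on $\mathbb C^N$ with $\operatorname{rank}P+\operatorname{rank}Q=N$.

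**Theorem 1.** *Let $H$ be in the dense or sparse class. Fix $c_0>0$ and put $\delta=\tau/10$. Suppose that (Irr) holds at $E$ and that $\rho(E)\ge c_0$.*

**(a) Local law.** *There is $r_0>0$ such that $M$ extends continuously to $[E-r_0,E+r_0]$, where $\|M\|\le C$ and $\operatorname{Im}M\ge c$. For every $\nu>0$,*
$$G(z)-M(z)\prec(N\eta)^{-1/2}+N^{-\delta}\qquad\text{if }|\operatorname{Re}z-E|\le r_0,\quad N^{-1+\nu}\le\eta\le N.$$

**(b) QUE.** *Let $\lambda_i,u_i$ be the eigenvalues and orthonormal eigenvectors of $H$, and put $\ell(B)=\langle B\operatorname{Im}M(E)\rangle/\langle\operatorname{Im}M(E)\rangle$. For deterministic $B$ with $\|B\|_\diamond\le1$,*
$$\mathbb E\sum_{|\lambda_i-E|,\,|\lambda_j-E|\le N^{-1+\delta}}|u_i^*Bu_j-\delta_{ij}\ell(B)|^2\prec N^{-\delta/2}.$$

**(c) Universality.** *Let $\lambda_i^{\rm GOE}$ be the eigenvalues of a GOE matrix with limiting spectrum $[-2,2]$. For every $n$ there is $c_n>0$ such that, for $\Phi\in C_c^\infty(\mathbb R^n)$,*
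$$\mathbb E\sum\Phi\big((N\rho(E)(\lambda_{i_j}-E))_{j\le n}\big)=\mathbb E\sum\Phi\big((N\lambda^{\rm GOE}_{i_j}/\pi)_{j\le n}\big)+O(N^{-c_n}).$$
*Both sums run over distinct indices $i_1,\dots,i_n$.*

Condition (Irr) cannot simply be dropped. A direct sum of two independent GOE matrices satisfies all the other hypotheses and violates (c). So does a GUE matrix written as a real matrix of twice the size.

*Che's model* is the sparse class with $A=0$ and
$$N\,\mathbb E\,w_{ab}w_{a+k,b+l}=\varphi(a/N,b/N,k,l)+O(1/N),\qquad |k|,|l|\le r,$$
for all but $O(N)$ pairs $(a,b)$, where $\varphi$ is a fixed piecewise Lipschitz function. Its symbol
$$\hat\varphi((\theta,s),(\theta',t))=\sum_{|k|,|l|\le r}\varphi(\theta,\theta',k,l)e^{2\pi i(sk-tl)}$$
is a nonnegative kernel on $[0,1)^2$. Fullness forces $\hat\varphi\ge c$ [C].

**Corollary 2.** *Condition (Irr) holds in each of the following cases, so Theorem 1 applies whenever $\rho(E)\ge c$.*

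1. *$\mathcal S$ is flat.*
2. *$A=0$, $|E|\ge c$, and $\mathbb E\|PH(I-P)\|_2^2\ge c\langle P\rangle\langle I-P\rangle$ for all orthogonal projections $P$.*
3. *$H$ is Che's model, $\mathbb EH^2\ge c$, $E\ne0$ is fixed, and $\iint_{J\times J^c}\hat\varphi>0$ for every measurable $J\subset[0,1)^2$ with $0<|J|<1$. If $\hat\varphi>0$ almost everywhere, $E=0$ is allowed too.*

Case 1 already removes fullness from Che's universality theorem and from the real symmetric bulk theorem of [EHR1]. Cases 2 and 3 go beyond flatness, and the symbol may vanish on open sets.

For a concrete example, let the upper triangle of $\sqrt NH$ be the five-point Laplacian of an i.i.d. field with unit variance and all moments. Then $\hat\varphi=(4-2\cos2\pi s-2\cos2\pi t)^2$ has a zero. The matrix $\mathbb EH^2$ is within $O(1/N)$ of the Toeplitz matrix with the positive symbol $\int\hat\varphi\,dt$. So case 3 applies at every bulk energy.

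We treat only the real symmetric bulk, and we do not allow the weak dependence outside neighbourhoods permitted in [AEK, EKS]. The exponents in (a) and (b) are not optimal.

**Ideas and credit.** The main new ingredient is Section 3, a dimension-free analysis of (1.1) under (Irr) alone. Condition (Irr) is a quantitative form of Gurvits' indecomposability [G]. The determinant used in Lemma 4 is related to the capacity formulas in [MS, K].

Section 4 uses the cumulant method of [HKR, EKS]. Deriving QUE from two resolvents is due to [CES], and the additional gain in expectation is used in [YY, GHW]. Using QUE to compare ensembles with different covariances goes back to [XYYY]. Sections 5 and 6 carry out these ideas for general correlations.

## 2. Preliminaries

Constants depend only on the constants in the hypotheses, and $N$ is large. We write $\|X\|_1=\langle(X^*X)^{1/2}\rangle$ and $\|X\|_{\max}=\max_{a,b}|X_{ab}|$. All random variables below have polynomially bounded moments, so $\prec$ bounds pass to expectations. We use the Ward identity $G^*G=\operatorname{Im}G/\eta$ freely.

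Define
$$\|B\|_*^2=\frac1N\sum_a\big(\|Be_a\|_\diamond^2+\|B^Te_a\|_\diamond^2\big).$$
Then $\|B\|\le\|B\|_\diamond$, $\ \|B\|_2\le\|B\|_*\le2\|B\|_\diamond$, and $\|B_1BB_2\|_*\le\|B_1\|_\diamond\|B\|_*\|B_2\|_\diamond$. In the sparse class these use the Schur test. If $X\prec\Lambda$, then for deterministic $B$ and $y$,
$$\langle XB\rangle\prec\Lambda\|B\|_*,\qquad\|BXy\|\prec\sqrt N\Lambda\|B\|_*\|y\|_\diamond. \tag{2.1}$$

In both classes, for $u,v\ge0$,
$$\sum_{\alpha_0,\dots,\alpha_k}|\kappa(\alpha_0,\dots,\alpha_k)|u_{\alpha_0}v_{\alpha_1}\le C_kN^{-1}q^{-(k-1)/2}\|u\|\|v\|. \tag{2.2}$$
Indeed, in the sparse class each cumulant is $O(N^{-1}q^{-(k-1)/2})$, and only $O(1)$ of them are nonzero once one label is fixed. The case $k=1$ gives
$$\begin{gathered}\mathbb E|\operatorname{Tr}WX|^2\le C\|X\|_2^2,\qquad\|\mathcal S[X]\|\le C\|X\|_1,\\ \|\mathcal S[X]\|\le CN^{-1/2}\|u\|\quad\text{if }|X_{bd}|\le u_d\text{ for all }b,d.\end{gathered} \tag{2.3}$$
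The second bound follows from the first by the singular value decomposition. The third includes $\|\mathcal S[X]\|\le C\|X\|_{\max}$.

Representation (1.2) also holds in the sparse class. Let $K^{bd}_{ca}=N\mathbb Ew_{ab}w_{cd}$ if $|a-c|\vee|b-d|\le r$ and zero otherwise, and halve it if also $|a-d|\vee|b-c|\le r$. Put $h_{bd}=\|K^{bd}\|_*$. In both classes,
$$\big\|(\|K^{bd}x\|_\diamond)_{b,d}\big\|\le C\|x\|_\diamond,\qquad\|h\|_\diamond\le C. \tag{2.4}$$
In the dense class, the second bound follows by averaging the first over a Gaussian vector $x$ of covariance $I/N$, since $\mathbb E\|Kx\|\ge c\|K\|_2$.

From (1.2) we get
$$(\mathcal S[Z]X)_{xy}=\frac1N\sum_{b,d}\Big(Z_{bd}X_{K^{bd}x,\,y}+Z_{b,\,K^{bd}x}X_{dy}\Big), \tag{2.5}$$
$$\langle Z\mathcal S[X]\rangle=\langle X\mathcal S[Z]\rangle=\frac1N\sum_{b,d}\Big(X_{db}\langle ZK^{bd}\rangle+\frac1N(Xe_b)^TK^{bd}Ze_d\Big). \tag{2.6}$$
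In the sparse class, (2.5) with $X=I$ writes $\mathcal S[Z]$ as an $r$-banded matrix with entries $O(\|Z\|_2)$, plus a matrix of $\diamond$-norm $O(N^{-1/2}\|Z\|)$. Hence, in both classes,
$$\|\mathcal S[Z]\|_\diamond\le C\|Z\|_2. \tag{2.7}$$

Let $\partial_X$ be the derivative in $H$ in the direction $X$. For a label $(a,b)$, let $\partial_{(a,b)}$ correspond to $X=\frac12(e_ae_b^T+e_be_a^T)$. We need the following standard expansion (cf. [EKS]).

**Lemma 3.** *Let $f$ be a polynomial of bounded degree, with coefficients $O(N^C)$, in the entries of boundedly many resolvents $G(z_j)$. Assume $|\operatorname{Im}z_j|\ge N^{-2}$ and $\|G(z_j)\|_{\max}\prec N^{\mu/2}$. For each $D$ there is $k_0$ such that*
$$\mathbb E\,w_\alpha f=\sum_{k=1}^{k_0}\frac1{k!}\sum_{\beta_1,\dots,\beta_k}\kappa(\alpha,\beta_1,\dots,\beta_k)\,\mathbb E\,\partial_{\beta_1}\cdots\partial_{\beta_k}f+O(N^{-D}).$$
*The same holds if $H$ contains an additional independent symmetric summand.*

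*Proof.* Let $w_{\mathcal J}$ be a product of entries, and let $W'$ be the restriction of $W$ to the union of their neighbourhoods. For any derivative $g$ of $f$, independence gives $\mathbb E(w_{\mathcal J}-\mathbb Ew_{\mathcal J})g(H-W')=0$.

Taylor expansion around $H$ therefore expresses $\mathbb Ew_{\mathcal J}g$ as $\mathbb Ew_{\mathcal J}\,\mathbb Eg$ plus terms of the same form with more derivatives. Iterating, we obtain $\mathbb Ew_\alpha f=\mathbb E\mathcal Pf$ plus remainders containing $k_0+1$ derivatives. Here $\mathcal P$ is a constant-coefficient operator of order at most $k_0$ that does not depend on $f$.

Each derivative comes with one entry, which is $\prec q^{-1/2}$, and one sum over $O(q^{1/2}N^{-\mu})$ labels. Since $\sum_\beta|W'_\beta|\prec N^{-\mu}$, the resolvent series shows that the bound on $\|G\|_{\max}$ persists on the segment from $H$ to $H-W'$. The remainders are thus $O(N^{C-\mu k_0/2})$, with the exponent $C$ independent of $k_0$.

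For polynomials in $W$ of degree at most $k_0$, both this expansion and the cumulant formula are exact. If the two operators differed, testing on the monomial corresponding to a lowest-order term of their difference would give a contradiction. ∎

## 3. The Dyson equation under irreducibility

Since $\rho(E)>0$, we have $|E|\le C$. The projections in (Irr) satisfy $\|PQ\|_2^2\le2\langle P\rangle\langle Q\rangle$. So (Irr) holds with $z$ in place of $E$, and with a smaller constant, whenever $|z-E|\le r_1$ for a small $r_1>0$.

Put $V=\operatorname{Im}M$, $V'=\eta+\mathcal S[V]$ and $L=V^{1/2}WMV^{-1/2}$. Equation (1.1) gives
$$V=M^*V'M=MV'M^*,\qquad\mathbb EL^*L=I-\eta V^{-1/2}M^*MV^{-1/2}, \tag{3.1}$$
$$V^{1/2}(A-z)MV^{-1/2}=I+\mathbb EL^2. \tag{3.2}$$

**Lemma 4.** *If $|z-E|\le r_1$, then $\mathcal S[V]\ge c\langle V\rangle$. If also $\rho(z)\ge c_0/2$, then $M$, $V$, $V'$ and their inverses have norm at most $C$.*

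*Proof.* Apply (Irr) with $Q=xx^*$ and with $P$ annihilating $(A-z)x$. This gives $\mathcal S[I]\ge c$. Let $v_1\ge\dots\ge v_N$ and $v_1'\ge\dots\ge v_N'$ be the eigenvalues of $V$ and $V'$.

*Step 1: comparison of eigenvalues.* By (3.1), $U=V'^{1/2}MV^{-1/2}$ is unitary, and
$$W=V^{-1/2}LU^*V'^{1/2},\qquad A-z=V^{-1/2}(I+\mathbb EL^2)U^*V'^{1/2}.$$
Also $\|\mathbb EL^2\|_1\le\mathbb E\|L\|_2^2\le1$.

For $1\le j\le k<N$, let $P_j$ project on the top $j$ eigenvectors of $V$, and let $Q$ project on the bottom $N-k$ eigenvectors of $V'$. With $\theta=(v'_{k+1}/v_j)^{1/2}$, we obtain
$$\mathbb E\|P_jWQ\|_2^2\le\theta^2,\qquad\|P_j(A-z)Q\|_2^2\le C\|P_j(A-z)Q\|_1\le C\theta.$$
Since $\mathbb E\|(P_k-P_j)(H-z)\|_2^2\le C(k-j)/N$, condition (Irr) for $P_k,Q$ gives
$$\theta^2+C\theta\ge ck(N-k)/N^2-C(k-j)/N.$$
Take $j=j(k)=k-\lfloor\varepsilon k(N-k)/N\rfloor$, with $\varepsilon\le1/2$ small and fixed. Then $\theta\ge ck(N-k)/N^2$. Consequently
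$$v_k'\ge\omega_kv_{j(k)},\qquad\omega_k=c\big(k(N+1-k)/N^2\big)^2,\qquad1\le k\le N. \tag{3.3}$$
The case $k=N$ follows from the bound on $\theta$ at $k=N-1$. Note that $\sum_k|\log\omega_k|\le CN$.

*Step 2: a determinant bound.* Let $\varrho$ be the probability measure with Stieltjes transform $\langle M\rangle$. Differentiating (1.1) gives $\partial_zM=M(I+\mathcal S[\partial_zM])M$. Hence
$$\langle M^{-1}\partial_zM\rangle=\langle M\rangle+\tfrac12\partial_z\langle M\mathcal S[M]\rangle.$$
Integrating, and matching the asymptotics at $z=i\infty$, we find
$$\frac1N\log|\det M|=\frac12\operatorname{Re}\langle M\mathcal S[M]\rangle-\int\log|x-z|\,\varrho(dx)\ge-C.$$
Here we used $|\langle M\mathcal S[M]\rangle|=|\langle\mathbb EL^2\rangle|\le1$. Since $\det V=|\det M|^2\det V'$, it follows that
$$\frac1N\sum_k\log\frac{v'_k}{\omega_kv_{j(k)}}+\frac1N\sum_k\log\frac{v_{j(k)}}{v_k}\le C. \tag{3.4}$$
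Every summand in (3.4) is nonnegative.

*Step 3: conclusion.* Fix a small $\gamma>0$. If $\gamma N\le i\le(1-\gamma)N$, then at least $c_\gamma N$ indices $k$ satisfy $j(k)\le i<k$. So the second sum in (3.4) counts $\log(v_i/v_{i+1})$ at least $c_\gamma N$ times. Therefore
$$v_{\lceil\gamma N\rceil}\le C_\gamma v_{\lfloor(1-\gamma)N\rfloor}. \tag{3.5}$$

Next, $\|\mathcal S[V]\|\le C\langle V\rangle$ and $\langle\mathcal S[V]\rangle=\langle V\mathcal S[I]\rangle\ge c\langle V\rangle$. So $v'_k\ge c\langle V\rangle$ for $k\le s_0N$, with a constant $s_0\in(0,1/2)$. For some $k\in[s_0N/2,s_0N]$, the $k$-th summand of the first sum in (3.4) is bounded. For this $k$ we have $v_{j(k)}\ge c\langle V\rangle$ and $j(k)\ge s_0N/4$.

By (3.5), for $\gamma<s_0/4$ we get $V\ge c_\gamma\langle V\rangle(I-P)$, where $P$ is a projection with $\langle P\rangle\le2\gamma$. By (2.3),
$$\mathcal S[V]\ge c_\gamma\langle V\rangle(c-C\gamma).$$
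A small $\gamma$ proves the first claim.

If $\rho(z)\ge c_0/2$, then $\operatorname{Im}(-M^{-1})=V'\ge c$, so $\|M\|\le C$. Then (1.1) gives $\|M^{-1}\|\le C$, and (3.1) gives $V\ge c$. ∎

For $M_1,M_2\in\{M,M^*\}$, define the stability operator $\mathcal BX=X-M_1\mathcal S[X]M_2$.

**Lemma 5.** *There is $\eta_*>0$ with the following property. If $|z-E|\le r_1$, $\rho(z)\ge c_0/2$ and $\eta\le\eta_*$, then $\|X\|_2\le C\|\mathcal BX\|_2$. This holds for all $X$ when $M_1=M_2$, and for all $X$ with $\langle VX\rangle=0$ when $M_1=M_2^*$.*

*Proof.* Consider any sequence of ensembles and points $z$ satisfying the hypotheses with fixed constants, with $\eta\to0$. Write $Z\approx Z'$ if $\mathbb E\|Z-Z'\|_2^2\to0$. We claim that
$$\|X\|_2\le C,\quad\mathcal BX\approx0\quad\Longrightarrow\quad X\approx\lambda V\text{ for some scalars }\lambda. \tag{3.6}$$
The lemma then follows by contradiction. Indeed, for $M_1=M_2=M$ the matrix $\mathcal BV=-2iVV'M+O(\eta)$ has $\|\cdot\|_2$-norm bounded below, and the case $M_1=M_2=M^*$ is its complex conjugate.

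*Step 1: an approximate intertwiner.* Replacing $X$ by $M_1\mathcal S[X]M_2$, we may assume $\|X\|\le C$. Put
$$Y=V^{-1/2}XV^{-1/2},\qquad\Sigma=V^{1/2}V'V^{1/2},$$
$$L_1=V^{1/2}WM_1^*V^{-1/2},\qquad L_2=V^{1/2}WM_2V^{-1/2}.$$
The hypothesis reads $\mathbb EL_1^*YL_2\approx Y$. By (3.1), $\mathbb EL_i^*L_i=I+O(\eta)$ and $\mathbb EL_i\Sigma L_i^*=\Sigma+O(\eta)$. Thus $Z=YL_2-L_1Y$ satisfies
$$\mathbb E\langle\Sigma Z^*Z\rangle=2\operatorname{Re}\langle\Sigma Y^*(Y-\mathbb EL_1^*YL_2)\rangle+O(\eta)\to0.$$
As $\Sigma\ge c$, we get $YL_2\approx L_1Y$.

Suppose that $F$ is random and that $\mathbb EF^*F$ and $\mathbb EFF^*$ are bounded. By duality and Cauchy–Schwarz, $Z\approx0$ implies $\mathbb E[ZF]\approx0$ and $\mathbb E[FZ]\approx0$. Consequently
$$Y\,\mathbb EL_2^2\approx(\mathbb EL_1^2)Y,\qquad\mathbb EL_2^*Y^*YL_2\approx Y^*Y. \tag{3.7}$$
Set $J=V^{1/2}(H-\operatorname{Re}z)M_2V^{-1/2}$ and $U'=V^{1/2}M_2^{-1}M_1^*V^{-1/2}$. By (3.1), $U'$ is unitary. By (3.2) and its complex conjugate,
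$$J=I+\mathbb EL_2^2+L_2+O(\eta),\qquad JU'=I+\mathbb EL_1^2+L_1+O(\eta).$$
Hence
$$YJ\approx JU'Y. \tag{3.8}$$

*Step 2: a quantitative Schur lemma.* We show that if $Y_1,Y_2$ are deterministic normal matrices with $Y_1J\approx JY_2$, then $Y_1\approx\lambda I$ for some scalars $\lambda$.

Condition (Irr) is stable under multiplication by deterministic $B_1,B_2$ that are bounded with bounded inverses. Indeed, $\|PB_1FB_2Q\|_2\ge c\|P'FQ'\|_2$, where $P',Q'$ project on the ranges of $B_1^*P$ and $B_2Q$. So (Irr) holds with $J$ in place of $H-E$.

Let $(x_i)$ and $(y_j)$ be orthonormal eigenbases of $Y_1$ and $Y_2$. Form the bipartite graph on $2N$ vertices with edge weights $\mathbb E|x_i^*Jy_j|^2$. Its weighted degrees are bounded.

Consider a vertex set with $m$ left and $m'$ right vertices, where $1\le m+m'\le N$ and, say, $m\ge m'$. Put $k=\lceil(m+m')/2\rceil$. Apply (Irr) to $k$ left vertices inside the set and $N-k$ right vertices outside it. This shows that the boundary of the set has weight at least $ck(N-k)/N\ge c'(m+m')$.

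By Cheeger's inequality, the graph Laplacian has spectral gap at least $c$. Its quadratic form, evaluated on the vector of eigenvalues of $Y_1$ and $Y_2$, equals $N\,\mathbb E\|Y_1J-JY_2\|_2^2$. This proves the assertion.

*Step 3: the two cases.* Suppose $M_1=M_2^*$. Then $L_1=L_2$ and $U'=I$. The Hermitian and anti-Hermitian parts of $Y$ each satisfy the hypothesis of Step 1. Step 2 applies to each of them and gives (3.6).

Suppose $M_1=M_2$. By (3.7) and the case just proved, $Y^*Y\approx s^2I$ for some $s\ge0$. By polar decomposition, $Y\approx\widetilde Y$, where $\widetilde Y$ is $s$ times a unitary. Both $\widetilde Y$ and $U'\widetilde Y$ are normal. So (3.8) and Step 2 give (3.6). ∎

**Proposition 6.** *There is $r_0>0$ such that the following hold.*

1. *$M$ is uniformly Lipschitz on the half-disc $|z-E|\le2r_0$, $\eta\ge0$. For $|\operatorname{Re}z-E|\le r_0$ and $\eta\le10$, we have $V\ge c$.*
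2. *For $|\operatorname{Re}z-E|\le r_0$ and all $\eta\ge0$, we have $\|M\|_\diamond\le C$. Moreover, $\|\mathcal B^{-1}X\|\le C\|X\|$ when $M_1=M_2$.*
3. *Let $z=E$. Given $B$, with $\ell(B)=0$ if $M_1=M_2^*$, there is $Y$ such that*
$$\langle BX\rangle=\langle Y\,\mathcal BX\rangle\ \text{ for all }X,\qquad\|Y\|_*\le C\|B\|_*,\qquad\|Y\|_\diamond\le C\|B\|_\diamond.$$

*Proof.* Wherever Lemma 5 applies and $M_1=M_2$, (2.3) gives
$$\|X\|\le\|\mathcal BX\|+C\|X\|_2\le C\|\mathcal BX\|.$$
So $\partial_zM=\mathcal B^{-1}M^2$ is bounded there. Take $r_0$ small. By continuity, if $\rho\ge3c_0/4$ at one point of the open half-disc, then $\rho\ge c_0/2$ on all of it. Such a point exists by hypothesis. Thus $M$ is Lipschitz on the half-disc, and Lemmas 4 and 5 extend to $\eta=0$.

For $r_0\le\eta\le C$, both $M$ and $M^{-1}$ are bounded, and $V\ge\eta M^*M\ge c$. By (3.1), $\mathbb EL_i^*L_i\le1-c$. So $Y\mapsto\mathbb EL_1^*YL_2$ is a strict contraction in operator norm, which bounds $\mathcal B^{-1}$. For larger $\eta$, use $\|M\|\le1/\eta$.

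In the sparse class, $M^{-1}$ is a banded matrix with bounded condition number, plus a matrix of $\diamond$-norm $O(N^{-1/2})$. The inverse of such a banded matrix decays exponentially off the diagonal [DMS]. A Neumann series gives $\|M\|_\diamond\le C$.

Finally, let $z=E$. If $M_1=M_2^*$, then $\mathcal BV=0$. By Lemma 5, in both cases the functional $\mathcal BX\mapsto\langle BX\rangle$ is well defined and has norm at most $C\|B\|_2$. Represent it by $Y$ with $\|Y\|_2\le C\|B\|_2$. Then $Y=B+\mathcal S[M_2YM_1]$, and (2.7) gives the stated bounds. ∎

In Che's model, $\langle M(z)\rangle$ converges pointwise to the Stieltjes transform of the limiting measure [C]. Suppose that (Irr) holds and the limiting density is positive at $E$. The continuity argument above then shows that $\rho(E)$ converges to that density. So Theorem 1 also applies with his definition of the bulk.

## 4. The local law

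Throughout this section, $|\operatorname{Re}z-E|\le r_0$, $\ N^{-1}\le\eta\le N$ and $\psi=(N\eta)^{-1}$. Put $\Delta=G-M$ and
$$D=WG+\mathcal S[G]G=I+(z-A+\mathcal S[G])G.$$
With $M_1=M_2=M$, direct computation gives
$$\mathcal B\Delta=-MD+M\mathcal S[\Delta]\Delta,\qquad\partial_XD=(I-D)XG-\mathcal S[GXG]G. \tag{4.1}$$

**Lemma 7.** *Suppose $G\prec\Gamma$, where $1\le\Gamma\le N^{\min(\tau/240,\,\mu/2)}$. Then $D\prec\Lambda_0:=\Gamma^7\psi^{1/2}+N^{-\delta}$.*

*Proof.* By (2.4) and (2.5), $D\prec\Gamma^2$. Suppose $D\prec\Lambda$ with $\Lambda_0\le\Lambda\le\Gamma^2$. We show that $D\prec\Lambda_0^{1/3}\Lambda^{2/3}$. The lemma follows by iteration.

Fix real $x,y$ of $\diamond$-norm one, and put $\mathcal D=D_{xy}$. Consider $j\ge1$ derivatives in directions $X=uv^T+vu^T$, where $\|u\|_\diamond,\|v\|_\diamond\le1$. By (4.1), the resulting derivative of $D$ is a sum of terms of two types:
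$$\pm(I-D)XG\cdots XG,\qquad\pm\mathcal S[GX\cdots XG]\,GX\cdots G.$$
In the second type there is at least one $X$ inside $\mathcal S$. So every summand in (2.5) contains a factor $G_{bu}$ or $G_{bv}$. By (2.4) and the Ward identity, this type is $\prec\Gamma^{j+2}\psi^{1/2}$. Writing $\hat x_{(c,d)}=|x_c|+|x_d|$, we obtain
$$\partial_{\beta_1}\cdots\partial_{\beta_j}\mathcal D\prec\Gamma^{j+2}\Big(\Lambda+\sum_i\hat x_{\beta_i}\Big). \tag{4.2}$$

Let $F=\mathcal D^{p-1}\overline{\mathcal D}^{\,p}$. In $\mathbb E|\mathcal D|^{2p}=\mathbb E\mathcal DF$, expand $\sum_{a,b}x_a\mathbb E\,w_{ab}G_{by}F$ by Lemma 3. The term with $k=1$ in which the derivative acts on $G_{by}$ cancels $\mathbb E(\mathcal S[G]G)_{xy}F$.

By (1.2), the other term with $k=1$ is
$$\frac1N\sum_{b,d}\mathbb E\,G_{by}\,\partial_{X^{bd}}F,\qquad X^{bd}=(K^{bd}x)e_d^T+e_d(K^{bd}x)^T.$$
By (4.1), $\partial_{X^{bd}}\mathcal D\prec\Gamma^3\|K^{bd}x\|_\diamond(|G_{dy}|+|x_d|+\Lambda)$. By (2.4) and the Ward identity, this term is $\prec\Lambda_0\Lambda\,\mathbb E|\mathcal D|^{2p-2}$.

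Now let $k\ge2$, and suppose that $m\le k$ factors of $F$ are differentiated. Insert (4.2) and multiply out. We bound the coefficient of $\mathbb E|\mathcal D|^{2p-1-m}$ in three cases.

* In the sparse class, $\sum|\kappa||x_a|\le Cq^{-(k-1)/2}$. The coefficient is $\prec\Gamma^{6k}q^{-(k-1)/2}$.
* In the dense class, the same bound holds for terms containing some $\hat x_{\beta_i}$. This is (2.2) with $u_\alpha=|x_a|$ and $v=\hat x$.
* The remaining dense terms contain $\Lambda^m$, $|x_a|$, and a component of $Gy$ at an index of $\alpha$ or of some $\beta_i$. By (2.2), the coefficient is
$$\prec\Gamma^{3k}\Lambda^mN^{-(k+1)/2}N\|Gy\|\prec\Gamma^{3k+1}\Lambda^mN^{-(k-2)/2}\psi^{1/2}.$$

In the third case with $k=2$, the bound is at most $\Lambda_0\Lambda^m$, and $m\le2$. All the other bounds are at most $(\Gamma^6q^{-1/8})^{k+1}\le N^{-\delta(m+1)}$. Young's inequality gives $\mathbb E|\mathcal D|^{2p}\prec(\Lambda_0^{1/3}\Lambda^{2/3})^{2p}$ for every $p$. ∎

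**Proof of Theorem 1(a).** For $\eta\le\eta'$ and real $E'$, we have $\|G(E'+i\eta)x\|\le(\eta'/\eta)\|G(E'+i\eta')x\|$. Integrating $\partial_\eta G=iG^2$ and using the Ward identity gives
$$G(E'+i\eta')\prec1\quad\Longrightarrow\quad G(E'+i\eta)\prec\eta'/\eta. \tag{4.3}$$

Put $c_1=\min(\nu,\delta)/8$, and let $\varepsilon>0$ be small. Suppose $G\prec1$ for $\eta\ge\eta'$, which is true for $\eta'=1$. On the range $\eta\ge\max(\eta'N^{-\varepsilon},N^{-1+\nu})$, (4.3) gives $G\prec N^\varepsilon$. Lemma 7 then gives $D\prec N^{-2c_1}$.

Let $\chi$ be the indicator of the event $\|\Delta\|_{\max}\le N^{-c_1}$. If $\chi\Delta\prec\Lambda$, then (2.5) gives, for $x,y$ of $\diamond$-norm one,
$$\chi(\mathcal S[\Delta]\Delta)_{xy}\prec\big(N^{-c_1}+N^{-1/2}\|\Delta y\|\big)\Lambda\prec N^{-c_1}\Lambda.$$
We have $\mathcal B^{-1}X=X+\mathcal B^{-1}(M\mathcal S[X]M)$, and the last term has norm at most $C\|X\|_{\max}$. So $\mathcal B^{-1}$ preserves $\prec$ bounds. Hence (4.1) gives $\chi\Delta\prec N^{-2c_1}+N^{-c_1}\Lambda$. By iteration, $\chi\Delta\prec N^{-2c_1}$.

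Apply this on a polynomially fine net. With overwhelming probability, $\|\Delta\|_{\max}$ avoids $[N^{-3c_1/2},N^{-c_1}/2]$ on the whole range. It is continuous in $z$ and at most $2/N$ at $\eta=N$. So $\chi=1$ throughout, and $G\prec1$ on the enlarged range.

Finitely many steps reach $\eta=N^{-1+\nu}$. Repeating the argument with $\Gamma=1$ gives $\Delta\prec\psi^{1/2}+N^{-\delta}$. ∎

Since $\nu$ is arbitrary, (4.3) also gives
$$G(z)\prec1+(N|\operatorname{Im}z|)^{-1}\qquad\text{for }|\operatorname{Re}z-E|\le r_0,\ z\notin\mathbb R. \tag{4.4}$$

## 5. Quantum unique ergodicity

From now on, $M=M(E)$ and $\mathring B=B-\ell(B)I$. In this section $N^{-1+\delta/2}\le\eta\le N^{-1+\delta}$, so $\psi\ge N^{-\delta}$.

Let $G=G(E+i\eta)$. For $z_1,z_2\in\{E\pm i\eta\}$, put $G_i=G(z_i)$. Let $M_i$ be $M$ or $M^*$ according to the sign of $\operatorname{Im}z_i$. By Theorem 1(a) and Proposition 6, $\Delta_i:=G_i-M_i\prec\psi^{1/2}$.

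A *chain* is a matrix $T=G_i$ or $T=\eta G_1BG_2$, where $B$ is deterministic and $\|B\|_\diamond\le C$. By the Ward identity, chains satisfy
$$T\prec1,\qquad\|Ty\|\prec\eta^{-1/2}\|y\|_\diamond,\qquad\|T\|\le C/\eta. \tag{5.1}$$
For $T=G_i$, let $D_T=D(z_i)$. For $T=\eta G_1BG_2$ we have $\partial_XT=-G_1XT-TXG_2$, and we define
$$D_T=WT+\mathcal S[G_1]T+\mathcal S[T]G_2=\eta BG_2+(z_1-A+\mathcal S[G_1])T+\mathcal S[T]G_2. \tag{5.2}$$

**Lemma 8.** *If $Y$ is deterministic and $\|Y\|_*\le1$, then $\langle YD_T\rangle\prec\psi$ and $\mathbb E\langle YD_T\rangle\prec q^{-1/2}$.*

*Proof.* Put $\mathcal D=\langle YD_T\rangle$. All entrywise derivatives of chains are $\prec1$. By (2.5) and (2.1), so are those of $\mathcal D$.

Expand $\mathbb E\mathcal DF$ by Lemma 3, with $F=1$ or $F=\mathcal D^{p-1}\overline{\mathcal D}^{\,p}$, using $\langle YWT\rangle=N^{-1}\sum w_{ab}(TY)_{ba}$. The term with $k=1$ in which the derivative acts on $T$ cancels the $\mathcal S$-terms of $D_T$. By (2.2), each term with $k\ge2$ has coefficient
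$$\prec N^{-1}\sum|\kappa|\,\|Ye_a\|_\diamond\le Cq^{-(k-1)/2}\le C\psi^{k+1}.$$
With $F=1$, this proves the bound in expectation.

For the moments, it remains to bound $\widetilde{\mathbb E}\langle\widetilde WTY\rangle\,\partial_{\widetilde W}\mathcal D$ and its analogue with $\overline{\mathcal D}$. Here $\widetilde W$ is an independent copy of $W$. Write $\partial_X\mathcal D=\langle X\nabla\rangle$. By (2.3), both quantities are at most $CN^{-2}\|TY\|_2\|\nabla\|_2$.

The matrix $\nabla$ is a sum of boundedly many terms $-T_1ZT_2$. Here $Z$ is one of
$$\eta YB,\qquad Y(z_i-A),\qquad Y\mathcal S[T_3],\qquad\mathcal S[T_3Y],$$
and $T_1,T_2,T_3$ are chains. By (2.3), $\|\mathcal S[T_3]\|+\|\mathcal S[T_3Y]\|\prec1$. By (5.1), $\|T_1Y\|_2+\|T_1\|_2\prec\eta^{-1/2}$. Hence $\|\nabla\|_2\prec\eta^{-3/2}$, and the remaining quantities are $\prec\psi^2$. Young's inequality gives $\mathbb E|\mathcal D|^{2p}\prec\psi^{2p}$. ∎

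Write $Z\prec_{\rm av}\Theta$ if $\langle ZY\rangle\prec\Theta\|Y\|_*$ uniformly in deterministic $Y$.

**Lemma 9.** *We have $\Delta_i\prec_{\rm av}\psi$. If $\ell(B)=0$, then $T=\eta G_1BG_2$ satisfies $T\prec_{\rm av}\psi$ and $\|T\|_2\prec\sqrt N\psi$.*

*Proof.* Let one of $X,Z$ be some $\Delta_i$, and let the other be a chain or some $\Delta_j$. Suppose $X\prec\Lambda$ and $Z\prec_{\rm av}\Theta$. We claim that
$$\langle Y\mathcal S[Z]X\rangle\prec(\Lambda\Theta+\psi)\|Y\|_*. \tag{5.3}$$
Apply (2.6) to $\langle Z\mathcal S[XY]\rangle$. The first summand is $\prec\Lambda\Theta h_{bd}\|Ye_b\|_\diamond$. In the second, use Cauchy–Schwarz, placing $K^{bd}$ next to $\Delta_i$. By (2.1) and (5.1), it is
$$\prec N^{-1}\sqrt{N\psi}\,\eta^{-1/2}h_{bd}\|Ye_b\|_\diamond=\psi h_{bd}\|Ye_b\|_\diamond.$$
Summing with (2.4) proves (5.3).

The Dyson equation at $E$ and (5.2) give
$$\Delta_1-M_1\mathcal S[\Delta_1]M_1=M_1\big(-D_{G_1}+\mathcal S[\Delta_1]\Delta_1+(z_1-E)G_1\big),$$
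$$T-M_1\mathcal S[T]M_2=M_1\big(-D_T+\mathcal S[\Delta_1]T+\mathcal S[T]\Delta_2+\eta BG_2+(z_1-E)T\big). \tag{5.4}$$
Test the first identity using Proposition 6(3), Lemma 8 and (5.3). A bound $\Delta_1\prec_{\rm av}\Theta$ then improves to $\Delta_1\prec_{\rm av}\psi+\psi^{1/2}\Theta$. Starting from $\Theta=1$, we get $\Delta_1\prec_{\rm av}\psi$.

In the same way, (5.4) shows that $T\prec_{\rm av}\Theta$ implies
$$\langle B'T\rangle\prec(\psi+\psi^{1/2}\Theta)\|B'\|_*,$$
provided that $z_1=z_2$ or $\ell(B')=0$. The only missing direction is $B'=I$ with $z_1=\bar z_2$. There the Ward identity and $\ell(B)=0$ give
$$\langle T\rangle=\langle B\operatorname{Im}(G-M)\rangle\prec\psi.$$
Iterating gives $T\prec_{\rm av}\psi$.

Finally, $\eta\|T\|_2^2=\eta\langle B^*(\operatorname{Im}G)B(\operatorname{Im}G)\rangle$. This is a linear combination of the four traces $\langle B^*\eta G_1BG_2\rangle$, so it is $\prec\psi$. ∎

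**Proof of Theorem 1(b).** Replace $B$ by $\mathring B$, so that $\ell(B)=\ell(B^*)=0$. Apply Proposition 6(3) to $B^*$, test (5.4), and take expectations. By Lemma 8,
$$\mathbb E\langle B^*T\rangle=\mathbb E\langle TY'\mathcal S[\Delta_1]\rangle+\mathbb E\langle T\mathcal S[\Delta_2Y']\rangle+O_\prec(q^{-1/2}+\eta),$$
where $Y'=YM_1$ satisfies $\|Y'\|_\diamond\le C$.

Both traces have the form $\langle Z\mathcal S[X]\rangle$ with $X\prec\psi^{1/2}$, $Z\prec_{\rm av}\psi$ and $\|Z\|_2\prec\sqrt N\psi$. By (2.6) and (2.1), such a trace is
$$\prec\psi^{3/2}+\frac{\sqrt{N\psi}}{N^2}\sum_{b,d}h_{bd}\|Ze_d\|\prec\psi^{3/2}.$$
Therefore $\eta\,\mathbb E\langle B^*(\operatorname{Im}G)B(\operatorname{Im}G)\rangle\prec\psi^{3/2}$.

Take $\eta=\eta_0:=N^{-1+\delta}$, and let $\Pi$ be the spectral projection of $H$ on $[E-\eta_0,E+\eta_0]$. Since $\Pi\le2\eta_0\operatorname{Im}G$,
$$\mathbb E\operatorname{Tr}(B^*\Pi B\Pi)\prec N\eta_0\psi^{3/2}=N^{-\delta/2}.\qquad\blacksquare$$

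## 6. Universality

### 6.1 QUE on the microscopic scale

Fix $0<\xi<\min(\delta,\mu)/4$, and let
$$\mathcal Z=\{z:|z-E|\le N^{-1+\xi},\ |\operatorname{Im}z|\ge N^{-1-\xi}\}.$$
Put $Z(z)=G(z)^2/N$. Let $\mathcal F$ be the family of all $G(z)$ and $Z(z)$ with $z\in\mathcal Z$. These matrices are symmetric and commute.

For scalars, write $a\simeq a'$ if $\mathbb E|a-a'|\prec N^{C\xi-\delta/8}$, with $C$ independent of $\xi$. Multiplication by a factor that is $\prec N^{C\xi}$ preserves this relation.

**Lemma 10.** *Uniformly in $\|B\|_*\le1$, $z\in\mathcal Z$, $X,X'\in\mathcal F$ and indices $b,d$,*
$$\langle(G(z)-M)\mathring B\rangle\simeq0,\qquad\langle Z(z)\mathring B\rangle\simeq0,\qquad N^{-1}(X\mathring BX')_{bd}\simeq0.$$

*Proof.* By (4.4) and the Ward identity, each $X\in\mathcal F$ satisfies
$$X\prec N^{C\xi},\qquad\|X\|_1\prec N^{C\xi},$$
$$\|Xe_b\|\prec N^{1/2+C\xi},\qquad\|(I-\Pi)Xe_b\|\prec N^{1/2-\delta/2+C\xi}.$$
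The bound on $\|G(z)\|_1$ uses a dyadic decomposition in $|\lambda_i-\operatorname{Re}z|$. The last bound follows by comparison with $G(E+i\eta_0)$.

First suppose $\|B\|_\diamond\le1$. By Theorem 1(b), $\epsilon_B=\|\Pi\mathring B\Pi\|$ satisfies $\mathbb E\epsilon_B\prec N^{-\delta/4}$. We show that all three quantities are $\prec N^{C\xi}(\epsilon_B+N^{-\delta/2})$.

For the third quantity, insert $I=\Pi+(I-\Pi)$ on both sides of $\mathring B$. For the other two, use
$$|\langle\phi(H)\mathring B\rangle|\le\epsilon_B\|\phi(H)\|_1+C\|(I-\Pi)\phi(H)\|_1.$$
For $\phi(H)=Z(z)$, the last term is $\prec(N\eta_0)^{-1}$. For $\phi(H)=G(z)-G(E+i\eta_1)$ with $\eta_1=N^{-1+\delta/2}$, it is $\prec\eta_1/\eta_0$. Moreover, $\langle(G(E+i\eta_1)-M)\mathring B\rangle\prec N^{-\delta/2}$ by Lemma 9. This proves the asserted bound.

Now let $\|B\|_*\le1$, and put $s=N^{\delta/8}$. Split $B=B'+B''$ with
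$$\|B'\|_\diamond\le s,\qquad B''=\sum_jx_jy_j^T,\qquad\frac1N\sum_j\|x_j\|_\diamond\|y_j\|_\diamond\le\frac1s.$$
In the dense class, $B''$ collects the singular values above $s$. In the sparse class, it collects the entries lying in rows or columns of $\ell^1$ norm above $s$.

By the first case, $B'$ contributes $\prec sN^{C\xi-\delta/4}$ in $L^1$. Since $|\ell(B'')|\le C/s$, the a priori bounds show that $B''$ contributes $\prec N^{C\xi}/s$. ∎

### 6.2 Matching the generators

Define
$$R_{bd}=\ell(K^{bd}),\qquad\sigma^2=\ell(R),\qquad\vartheta=\langle M\mathring R\rangle.$$
The matrices $\operatorname{Re}M$ and $V$ are real symmetric, and $\langle V\mathring R\rangle=0$. So $R$, $\sigma^2$ and $\vartheta$ are real. By (2.4), $\|R\|_\diamond\le C$. By (2.6) and $\|K^{bd}\|\le\sqrt Nh_{bd}$,
$$\sigma^2=\langle V\mathcal S[V]\rangle/\langle V\rangle^2+O(N^{-1/2}).$$
Lemma 4 therefore gives $c\le\sigma^2\le C$.

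Let $W_0$ be an independent GOE matrix. It satisfies (1.2) with $K^{bd}=\delta_{bd}I$. For $0\le t\le t_*:=N^{-1+\delta/16}$, set
$$H_t^0=A-\vartheta t+\sqrt{1-t}\,W,\qquad H_t=H_t^0+\sigma\sqrt t\,W_0.$$
Both matrices belong to the same class as $H$ and satisfy (Irr), uniformly in $t$. The data of their Dyson equations differ from $(A,\mathcal S)$ by $O(t)$ in operator norm.

By Proposition 6(2) and the contraction principle, these equations have solutions $M(z)+O(t)$ for $z$ near $E$. These solutions have positive imaginary part, so they are the solutions in the sense of (1.1). Thus everything proved so far applies to $H_t^0$ and $H_t$. In Lemma 10 we may keep the original $M$ and $\ell$, at a negligible cost $N^{C\xi}t$.

**Lemma 11.** *Let $f=\prod_{j=1}^n\langle G(z_j)\rangle$ with $z_j\in\mathcal Z$. Then $\mathbb Ef(H_{t_*})-\mathbb Ef(H)\prec N^{C\xi-\delta/16}$, where $C=C(n)$.*

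*Proof.* All resolvents in this proof are those of $H_t$. Let $\mathcal Lf=\widetilde{\mathbb E}\,\partial_{\widetilde W}^2f$, and let $\mathcal L_0$ be the corresponding operator for the GOE. Write $G_j=G(z_j)$ and $Z_j=Z(z_j)$. Let $f_j$ and $f_{jl}$ denote $f$ with the indicated factors removed. Then $N^{-1}\partial_If=-\sum_jf_j\langle Z_j\rangle$, and (1.2) gives
$$\frac1N\mathcal Lf=2\sum_jf_j\langle Z_j\mathcal S[G_j]\rangle+\sum_{j\ne l}f_{jl}\,\frac2{N^2}\sum_{b,d}(Z_lK^{bd}Z_j)_{db}. \tag{6.1}$$

Apply Lemma 10 first to each $K^{bd}$, using $\sum h_{bd}\le CN$, and then to $R$. This gives
$$\frac1N\sum_{b,d}(G_j)_{db}\langle Z_jK^{bd}\rangle\simeq\langle G_jR\rangle\langle Z_j\rangle\simeq(\sigma^2\langle G_j\rangle+\vartheta)\langle Z_j\rangle.$$
Likewise, for $X,X'\in\mathcal F$,
$$\frac1{N^2}\sum_{b,d}(XK^{bd}X')_{bd}\simeq\frac1N\langle XRX'\rangle\simeq\frac{\sigma^2}N\langle XX'\rangle.$$
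The same holds with the entry $db$ in place of $bd$. For the GOE covariance these relations are exact, with $\sigma=1$ and $\vartheta=0$. By (2.6) and (6.1),
$$N^{-1}\big(\mathcal Lf-\sigma^2\mathcal L_0f+2\vartheta\,\partial_If\big)\simeq0. \tag{6.2}$$

Now differentiate $\mathbb Ef(H_t)$ in $t$. Use Gaussian integration by parts for $W_0$ and Lemma 3 for $W$. Entrywise derivatives of $f$ of order $k+1$ are $\prec N^{(n+k+1)\xi}$, and $\sum|\kappa|\le CNq^{-(k-1)/2}$ by (2.2). Hence
$$\frac d{dt}\mathbb Ef(H_t)=-\frac12\mathbb E\big(\mathcal Lf-\sigma^2\mathcal L_0f+2\vartheta\,\partial_If\big)+O_\prec(N^{1+C\xi}q^{-1/2}).$$
By (6.2), this is $\prec N^{1+C\xi-\delta/8}$. Integrating up to $t_*$ proves the lemma. ∎

### 6.3 Proof of Theorem 1(c)

*Comparison of $H$ and $H_{t_*}$.* By inclusion–exclusion, it suffices to compare sums over unrestricted indices. The Helffer–Sjöstrand formula, applied in each variable, writes such a sum as
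$$\int_{\mathbb C^n}\Psi(\zeta)\prod_{j=1}^n\langle G(E+\zeta_j/N)\rangle\,d\zeta.$$
Here $\Psi$ is deterministic, has bounded support, and satisfies $|\Psi(\zeta)|\le C\prod_j|\operatorname{Im}\zeta_j|$.

By (4.4), the region where some $|\operatorname{Im}\zeta_j|<N^{-\xi}$ contributes $\prec N^{-\xi}$ in expectation. On the rest of the domain, Lemma 11 applies. Choosing $\xi$ small in terms of $n$ and $\delta$, we find that the statistics of $H$ and $H_{t_*}$ differ by $O(N^{-c})$.

*Comparison of $H_{t_*}$ and the GOE.* We use [LSY, Theorem 2.2], in the following form.

> Let $X$ be deterministic and real symmetric with $\|X\|\le N^C$, and put $m_X(z)=\langle(X-z)^{-1}\rangle$. Let $N^{-1+\varepsilon}\le g\le N^{-\varepsilon}$ and $g'\le N^{-\varepsilon}$. Suppose that $c\le\operatorname{Im}m_X\le C$ for $|\operatorname{Re}z-E|\le g'$ and $g\le\eta\le10$. Let $gN^\varepsilon\le s\le N^{-\varepsilon}g'^2$. Then the conclusion of Theorem 1(c) holds for $X+\sqrt sW_0$, with $\rho(E)$ replaced by $\rho_{\rm fc}(E)=\pi^{-1}\operatorname{Im}m_{\rm fc}(E+i0)$. Here $m_{\rm fc}(z)$ is the unique solution in the upper half-plane of $m=m_X(z+sm)$.

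Condition on $X=H^0_{t_*}$. Take $s=\sigma^2t_*$, $g=N^{-1+\delta/32}$ and $g'=N^{-1/4}$. By Theorem 1(a), Proposition 6(1) and a net argument, the hypotheses hold with overwhelming probability.

On the same event, for a small $c>0$ and every $0<\eta\le1/N$, the map $m\mapsto m_X(E+i\eta+sm)$ sends the disc $|m-\langle M\rangle|\le N^{-c}$ into itself. By Brouwer's theorem and uniqueness, $m_{\rm fc}(E+i\eta)$ lies in this disc. Hence $\rho_{\rm fc}(E)=\rho(E)+O(N^{-c})$.

By (4.4), the number of eigenvalues of $H_{t_*}$ within $C/N$ of $E$ is $\prec1$. So replacing $\rho_{\rm fc}(E)$ by $\rho(E)$ changes the statistic by $O_\prec(N^{-c})$. This completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 2

We use the identity
$$\mathbb E\|P(H-E)Q\|_2^2=\langle P\mathcal S[Q]\rangle+\|P(A-E)Q\|_2^2. \tag{7.1}$$
Case 1 is immediate.

In case 2, the projections $Q$ and $I-P$ have equal rank, so $\|Q-(I-P)\|_2^2=2\|PQ\|_2^2$. Therefore
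$$\mathbb E\|PW(I-P)\|_2^2\le2\langle P\mathcal S[Q]\rangle+C\|PQ\|_2^2,$$
and (7.1) gives (Irr).

In case 3, let $\langle P\rangle+\langle Q\rangle=1$. We show that $\langle P\mathcal S[Q]\rangle\ge c\langle P\rangle\langle Q\rangle$ in two situations: when $Q=I-P$, and when $\hat\varphi>0$ almost everywhere. By case 2 and (7.1), this suffices.

If $\langle P\rangle\le\varepsilon$, then $\mathcal S[I]\ge c$ and (2.3) give $\langle P\mathcal S[Q]\rangle\ge(c-C\varepsilon)\langle P\rangle$. The case $\langle Q\rangle\le\varepsilon$ is symmetric. So fix a small $\varepsilon$, and assume that both traces lie in $[\varepsilon,1-\varepsilon]$.

Partition $\{1,\dots,N\}$ into intervals of length comparable to $\sqrt N$. Let $I_\theta$ be the interval containing $\lfloor N\theta\rfloor+1$. Define
$$f_{\theta,s}(a)=|I_\theta|^{-1/2}e^{2\pi isa}\mathbf 1_{a\in I_\theta},\qquad p_P(\theta,s)=f_{\theta,s}^*Pf_{\theta,s}\in[0,1].$$
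Then $\int p_P=\langle P\rangle$. For $|k|\le r$, the Fourier coefficient $\int p_P(\theta,s)e^{2\pi isk}ds$ equals the average of $P_{a+k,a}$ over $a\in I_\theta$, up to $O(N^{-1/2})$. The transposed pairing and the $O(N)$ exceptional labels contribute $O(1/N)$ to $\langle P\mathcal S[Q]\rangle$. Hence, uniformly in $P$ and $Q$,
$$\begin{aligned}\langle P\mathcal S[Q]\rangle&=\frac1{N^2}\sum_{a,b,k,l}\varphi\Big(\frac aN,\frac bN,k,l\Big)P_{a+k,a}Q_{b,b+l}+o(1)\\&=\iint\hat\varphi(x,y)\,p_P(x)\,p_Q(y)\,dx\,dy+o(1).\end{aligned}$$

Suppose that this tends to zero along a sequence. Take weak-$*$ limits $p,p'$ of $p_P,p_Q$. Their integrals lie in $[\varepsilon,1-\varepsilon]$, and $\iint\hat\varphi(x,y)p(x)p'(y)\,dx\,dy=0$. This is impossible if $\hat\varphi>0$ almost everywhere.

If $Q=I-P$, then $p'=1-p$. Choose $J$ with $\{p=1\}\subset J\subset\{p>0\}$ and $0<|J|<1$. Then $\hat\varphi=0$ almost everywhere on $J\times J^c$, contrary to the hypothesis. ∎

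## References

[AEK] O. Ajanki, L. Erdős, T. Krüger, *Stability of the matrix Dyson equation and random matrices with correlations*, Probab. Theory Related Fields 173 (2019).

[BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[C] Z. Che, *Universality of random matrices with correlated entries*, Electron. J. Probab. 22 (2017).

[CES] G. Cipolloni, L. Erdős, D. Schröder, *Eigenstate thermalization hypothesis for Wigner matrices*, Comm. Math. Phys. 388 (2021).

[DMS] S. Demko, W. Moss, P. Smith, *Decay rates for inverses of band matrices*, Math. Comp. 43 (1984).

[EHR1] L. Erdős, J. Henheik, V. Riabov, *Cusp universality for correlated random matrices*, Comm. Math. Phys. 406 (2025).

[EHR2] L. Erdős, J. Henheik, V. Riabov, *Anomalous rate of eigenstate thermalisation at singularities of the density of states*, arXiv:2607.03546.

[EKS] L. Erdős, T. Krüger, D. Schröder, *Random matrices with slow correlation decay*, Forum Math. Sigma 7 (2019).

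[G] L. Gurvits, *Classical complexity and quantum entanglement*, J. Comput. System Sci. 69 (2004).

[GHW] A. Guionnet, J. Huang, X. Wang, *Bulk universality for polynomials of Wigner matrices*, arXiv:2612.10014.

[HKR] Y. He, A. Knowles, R. Rosenthal, *Isotropic self-consistent equations for mean-field random matrices*, Probab. Theory Related Fields 171 (2018).

[HRS] J. W. Helton, R. Rashidi Far, R. Speicher, *Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints*, Int. Math. Res. Not. (2007).

[K] V. Kargin, *Fuglede–Kadison determinants of shifted matrix semicircles*, arXiv:2610.15180.

[LSY] B. Landon, P. Sosoe, H.-T. Yau, *Fixed energy universality of Dyson Brownian motion*, Adv. Math. 346 (2019).

[MS] T. Mai, R. Speicher, *Fuglede–Kadison determinants of matrix-valued semicircular elements and capacity estimates*, arXiv:2406.15922.

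[XYYY] C. Xu, F. Yang, H.-T. Yau, J. Yin, *Bulk universality and quantum unique ergodicity for random band matrices in high dimensions*, arXiv:2207.14533.

[YY] H.-T. Yau, J. Yin, *Delocalization of one-dimensional random band matrices*, arXiv:2501.01718.
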